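\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\TT{\mathbb T}
\def\DD{\mathcal D}
\def\GG{\mathcal G}
\def\LL{\mathcal L}
\def\BB{\mathcal B}
\def\St{\mathcal S}
\def\OO{\mathcal O}
\def\eps{\varepsilon}
\def\dx{\partial_x}
\def\dy{\partial_y}
\def\dt{\partial_t}
\def\Dt{\mathbf D_t}
\def\by{\bar y}
\def\bu{\bar u}
\def\Ist{I_{\rm st}}
\def\Ian{I_{\rm an}}
\def\dist{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Well-posedness of the hydrostatic Euler equations]{On the exact condition for the local well-posedness of the hydrostatic Euler equations in Sobolev spaces}
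\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the data near which the two dimensional hydrostatic Euler equations are locally well-posed with vorticity in $H^s$, $s\geq4$. The necessary and sufficient condition is that every vertical profile of the velocity has only non-degenerate critical points and stays spectrally stable under small smooth perturbations. No convexity, monotonicity, or genericity is assumed. Where the condition fails, analyticity in the horizontal variable alone suffices for existence. We also find an open set of data with spectrally stable profiles whose generic element has no $H^s$ solution.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Cauchy problem for the hydrostatic Euler equations, which describe an ideal fluid in a thin channel. The system loses one horizontal derivative, and it is known to be
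\begin{itemize}
\item locally well-posed for analytic data,
\item locally well-posed in Sobolev spaces if the velocity is strictly convex or concave across the channel,
\item ill-posed in Sobolev spaces near unstable shear flows.
\end{itemize}
Our purpose is to close the gap between the last two statements.

\subsection{The Hydrostatic Euler Equations}
For $x\in\RR$ or $x\in\TT=\RR/2\pi\mathbb Z$, and $0\le y\le1$, the equations are
\begin{equation}\label{eq:HE}
\Dt u+\dx p=0,\qquad \dx u+\dy v=0,\qquad \dy p=0,\qquad v|_{y=0,1}=0,
\end{equation}
where $\Dt=\dt+u\dx+v\dy$. We normalize $\int_0^1u\,dy=0$, so that $p=-\int_0^1u^2\,dy$. If $\GG$ is the inverse of $\dy^2$ with Dirichlet conditions, the system is equivalent to the following equation for the vorticity $\omega=\dy u$:
\begin{equation}\label{eq:vort}
\Dt\omega=0,\qquad u=\dy\GG\omega,\qquad v=-\dx\GG\omega.
\end{equation}

A \emph{profile} is a real function $U\in C^3[0,1]$. The linearization of \eqref{eq:vort} at the shear flow $(U(y),0)$ is $\dt\theta+\LL_U\dx\theta=0$, where $\LL_U=U-U''\GG$. Let
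\[
D_U(z)=\int_0^1\frac{dy}{(U(y)-z)^2},\qquad z\in\CC_+=\{\Im z>0\}.
\]
If $D_U(z)=0$, then $\psi=(U-z)\int_0^y(U-z)^{-2}$ vanishes at $y=0,1$ and solves $(U-z)\psi''=U''\psi$. Thus $\LL_U\psi''=z\psi''$, and the mode $e^{ik(x-zt)}\psi''$ grows at a rate proportional to $k$. We call $U$ \emph{stable} if $D_U$ has no zero in $\CC_+$.

\subsection*{Summary of previous results}
The Sobolev theory under the Rayleigh condition $\dy^2u\geq\sigma>0$ goes back to Brenier~\cite{Br} and Grenier~\cite{Gr}. Masmoudi and Wong~\cite{MW} proved well-posedness under this condition for $\omega_0\in H^s$, $s\geq4$. Analytic solutions were constructed in~\cite{KTVZ}. Kukavica, Masmoudi, Vicol, and Wong~\cite[Theorem~3.2 and Remark~3.3]{KMVW} combined the two settings. Their data are strictly convex or concave on some intervals of $x$, and analytic in $(x,y)$ over the rest of the line. In the other direction, Renardy~\cite{Re} proved linear ill-posedness at unstable shear flows, and Han-Kwan and Nguyen~\cite{HN} showed that the solution map is not H\"older continuous at an unstable analytic shear flow. We do not know of a published Sobolev existence theorem for \eqref{eq:HE} which dispenses with the Rayleigh condition.

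Spectral conditions have been used for related models. For long waves with a free surface, Teshukov~\cite{Te85,Te92} found hyperbolicity conditions and Riemann invariants for monotone profiles, and used them to study the Cauchy problem. See~\cite{CEGP} for an account of this theory, including profiles with one maximum, and~\cite{KC} for rigid walls. For the Vlasov--Dirac--Benney equation with a smooth distribution function, Han-Kwan and Rousset~\cite{HR} proved well-posedness under a Penrose condition.

\subsection*{Main results}
We answer the following question. \emph{Near which data are the equations \eqref{eq:HE} well-posed in $H^s$?} By Theorem~\ref{thm:iff}, they are exactly the data whose profiles $u_0(x,\cdot)$ lie in the interior of the set of stable profiles and have no degenerate critical point. Proposition~\ref{prop:crit} describes these profiles explicitly. Theorem~\ref{thm:line} extends the hydrostatic Euler theorem of~\cite{KMVW}: convexity is replaced by this condition, and analyticity is needed only in $x$. Theorem~\ref{thm:cubic} shows that the restriction on critical points is not redundant, so spectral stability, even on an open set of data, does not imply well-posedness.

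The main difficulty comes from the singularities of $D_U$, which lie at the critical values and the wall values of $U$. As $x$ varies these values collide, and a perturbation of the datum cannot in general prevent this. For instance, $u_0(x,1)-u_0(x,0)$ may change sign. Near a collision, nearly neutral modes appear, and the coefficients in the equations for the linearized Riemann invariants become unbounded. The weight $1/\dy\omega$ of \cite{Br,MW} is not available either, since $\dy\omega$ changes sign.

We first show that all nearly neutral modes at a given velocity $c$ carry energy of one sign $\sigma_c$. We then rewrite the indefinite form $\int\theta^2/\dy\omega$ so that it makes sense at inflection points, and compose it with $P(\LL)$, where $P$ is a polynomial with $P(c)=\sigma_c$. The use of such a polynomial is borrowed from the theory of definitizable operators~\cite{La}. The remaining directions are controlled by transported quantities modeled on Teshukov's invariants. The resulting energy is local in $x$, so solutions can be glued by finite speed of propagation, as in~\cite{KMVW}. The necessity proof uses a rescaling of Lax--Mizohata type (cf.~\cite{Me,HN}).

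Well-posedness is meant throughout without loss of derivatives. We do not decide whether the data of Theorem~\ref{thm:cubic} have solutions of lower regularity, and we do not treat the Prandtl equations.

\section{The main results for the hydrostatic Euler equations}

\begin{definition}
A profile $U$ is \emph{non-degenerate} if $|U'|+|U''|>0$ on $[0,1]$. It is \emph{robustly stable} if there are $k$ and $\eps>0$ such that $U+h$ is stable for all real $h\in C^\infty[0,1]$ with $\|h\|_{C^k}<\eps$. It is \emph{strongly stable} if it has both properties. The set of strongly stable profiles is denoted by $\St$.
\end{definition}

Throughout, $s\geq4$ is an integer. If $\omega_0\in H^s$, then $x\mapsto u_0(x,\cdot)$ is H\"older continuous with values in $C^3$.

\begin{theorem}\label{thm:iff}
Let $H^s=H^s(\TT\times(0,1))$, and let $\OO$ be the set of $\omega_0\in H^s$ such that $u_0(x,\cdot)\in\St$ for all $x$.
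\begin{itemize}
\item[(i)] The set $\OO$ is open. Each of its points has a neighborhood on which \eqref{eq:vort} has a unique solution in $C([0,T];H^s)$, with a common $T>0$. The solution map is bounded and continuous into this space, and it is Lipschitz from $L^2$ to $C([0,T];L^2)$.
\item[(ii)] Let $F_M$ be the set of data having a solution of norm at most $M$ in $L^\infty(0,1/M;H^s)$. If $\omega_0\notin\OO$, then no $F_M$ is a neighborhood of $\omega_0$. The data outside $\OO$ which have a solution in $L^\infty(0,T;H^s)$ for some $T>0$ form a meager subset of $H^s$.
\end{itemize}
\end{theorem}

On the line, $H^s_{\rm uloc}$ has the norm $\sup_j\|\omega\|_{H^s((j,j+2)\times(0,1))}$. For $I\subset\RR$ we write $I^\tau=\{x\in\CC:\dist(x,I)<\tau\}$.

\begin{theorem}\label{thm:line}
Let $\omega_0\in H^s_{\rm uloc}$, and let $\RR=\Ist\cup\Ian$ for two sets with the following properties.
\begin{itemize}
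\item The profiles $u_0(x,\cdot)$, $x\in\Ist$, lie in a subset of $\St$ which is compact in $C^3$.
\item For some $\tau>0$, the map $x\mapsto\omega_0(x,\cdot)\in H^s(0,1)$ has a bounded holomorphic extension from $\Ian^\tau\cap\RR$ to $\Ian^\tau$.
\end{itemize}
Then for some $T>0$ the equation \eqref{eq:vort} has a solution $\omega\in L^\infty(0,T;H^s_{\rm uloc})\cap C([0,T];H^s_{\rm loc})$ whose pressure is continuous in time with values in the bounded holomorphic functions on $\Ian^{\tau'}$, for some $\tau'>0$. There is only one solution in this class.
\end{theorem}

\begin{remark}
Profiles with $U''\neq0$ on $[0,1]$ are stable by Rayleigh's criterion, hence strongly stable. So Theorem~\ref{thm:line} covers the data of~\cite[Theorem~3.2]{KMVW}. The Couette profile $U=y$ has $D_U=1/(z(z-1))$ and belongs to $\St$ by Proposition~\ref{prop:crit}. Therefore the theorem applies, with $\Ian=\emptyset$, to
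\[
\omega_0=1+a(x)(2y-1)\qquad\text{for every }a\in H^s_{\rm uloc}(\RR),
\]
and to all small $H^s_{\rm uloc}$ perturbations of this datum. Such flows pass from convex to concave without being analytic anywhere.
\end{remark}

\begin{theorem}\label{thm:cubic}
Let $s\geq10$ and let $\delta>0$ be small. The datum $3(y-\frac12)^2+\delta\sin x$ has a neighborhood in $H^s(\TT\times(0,1))$ in which all profiles of all data are robustly stable, while only a meager set of data has a solution in $L^\infty(0,T;H^s)$ for some $T>0$.
\end{theorem}

The proofs are arranged as follows.
\begin{itemize}
\item In Section~\ref{sec:profiles} we derive explicit conditions from strong stability.
\item In Section~\ref{sec:linear} we deduce from them an $L^2$ estimate for the linearized equation.
\item In Section~\ref{sec:exist} we construct and glue local solutions, proving Theorems~\ref{thm:iff}(i) and~\ref{thm:line}.
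\item In Section~\ref{sec:nec} we prove Theorems~\ref{thm:iff}(ii) and~\ref{thm:cubic}.
\end{itemize}
The letters $C$ and $\kappa$ denote large and small positive constants.

\section{Strongly stable profiles}\label{sec:profiles}

The \emph{singular values} of a real function $V\in C^3(I)$ on a compact interval are its critical values and its values at the endpoints. We set
\[
N_V[b](z)=\int_I\frac{b(y)\,dy}{(V(y)-z)^2},\qquad K_V(S)=\sum_{y\in S}\frac{V''(y)}{|V'(y)|^3},
\]
so that $D_V=N_V[1]$ when $I=[0,1]$. Values at real $z$ are always limits from $\CC_+$.

\begin{lemma}\label{lem:bv}
Let $U\in C^3(I)$, and let $\mathcal C\subset\overline{\CC_+}$ be a compact set containing no singular value of $U$. For $V$ near $U$, the function $N_V[b](z)$ is continuous in $(V,b,z)\in C^3\times C^2\times\mathcal C$ and is bounded by $C\|b\|_{C^2}$. If $b\in H^1$, its boundary values are attained in $L^2$, and its $L^2$ norm on each horizontal section of $\mathcal C$ is at most $C\|b\|_{H^1}$. For real $b$ and $w\in\mathcal C\cap\RR$,
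\begin{equation}\label{eq:Im}
\Im N_V[b](w)=\pi\sum_{V(y)=w}\frac{b'V'-bV''}{|V'|^3},\qquad \Im N_V[1](w)=-\pi K_V(V^{-1}(w)).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to work near a real $w_0\in\mathcal C$. The set $U^{-1}(w_0)$ consists of finitely many interior points at which $U'\neq0$. If $\chi$ is a cutoff to a small neighborhood of one of them, then
\[
\int\frac{\chi b\,dy}{(V-z)^2}=\int\frac{f'(w)\,dw}{w-z},\qquad f=\frac{\chi b}{|V'|}\circ V^{-1}.
\]
The compactly supported function $f'\in C^1$ depends continuously on $(V,b)$, and $\|f'\|_{L^2}\leq C\|b\|_{H^1}$. The claims follow from the Plemelj formula and the H\"older and $L^2$ bounds for the Cauchy integral.
\end{proof}

Let $U$ be a non-degenerate profile. Denote by $Z$ the finite set consisting of $0$, $1$, and the critical points, and let $\Sigma=U(Z)$. For $c\in\Sigma$ put $Z_c=Z\cap U^{-1}(c)$ and $R_c=U^{-1}(c)\setminus Z$. An endpoint which is not critical is called a \emph{simple wall}. The inward slopes are $\nu_0=U'(0)$ and $\nu_1=-U'(1)$.

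\begin{proposition}\label{prop:crit}
The set $\St$ is open in $C^3$. A non-degenerate profile $U$ belongs to $\St$ if and only if the following two conditions hold.
\begin{itemize}
\item[(S1)] $D_U$ has no zero in $\overline{\CC_+}\setminus\Sigma$.
\item[(S2)] For each $c\in\Sigma$ there is $\sigma_c\in\{1,-1\}$ such that
\begin{itemize}
\item[(a)] $\sigma_cU''(a)>0$ at each critical point $a\in Z_c$;
\item[(b)] $\sigma_c(U'(b)-U'(a))>0$ for all $a<b$ in $Z_c$;
\item[(c)] $\sigma_cK_U(S\cup R_c)>0$ for each nonempty proper subset $S$ of $Z_c$ consisting of simple walls.
\end{itemize}
\end{itemize}
\end{proposition}

Condition (S2) is automatic if $U$ is injective on $Z$. By (b), each $Z_c$ contains at most one critical point. Here we prove that (S1) and (S2) are necessary. The other assertions are proved at the end of Section~\ref{sec:linear}.

Choose disjoint closed intervals $I_a$, $a\in Z$, which are neighborhoods of $a$ in $[0,1]$. We require that $U(I_a)\cap\Sigma=\{U(a)\}$, that $U'\neq0$ on $I_a$ if $a$ is a simple wall, and that $U''\neq0$ on $I_a$ if $a$ is critical. As $z\to0$ in $\overline{\CC_+}\setminus\{0\}$,
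\begin{equation}\label{eq:asym}
T_a(z):=\int_{I_a}\frac{dy}{(U-U(a)-z)^2}\sim
\begin{cases}-1/(\nu_az)&\text{if $a$ is a simple wall},\\ \gamma_az^{-3/2}&\text{if $a$ is critical},\end{cases}
\end{equation}
where $\gamma_a>0$ if $U''(a)<0$, and $i\gamma_a>0$ if $U''(a)>0$. To see this, put $y-a=|z|\by$ or $y-a=|z|^{1/2}\by$, respectively. Then $(U-U(a))/|z|$ tends in $C^3_{\rm loc}$ to $U'(a)\by$ or $U''(a)\by^2/2$. The contribution of $|\by|>R$ is uniformly small for large $R$, and Lemma~\ref{lem:bv} applies to the rest, at the point $z/|z|$. The limiting integrals are elementary.

\begin{lemma}\label{lem:tip}
Let $F$ be holomorphic near $\zeta_0\in\RR$ and real on $\RR$, with $F(\zeta_0)=0\neq F'(\zeta_0)$. Let $F_n$ be continuous on a closed upper half-disc centered at $\zeta_0$, holomorphic inside, and uniformly convergent to $F$. If $F'(\zeta_0)\Im F_n<0$ on the diameter, then $F_n$ has a zero in $\CC_+$ for large $n$.
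\end{lemma}

\begin{proof}
We may assume that $F'(\zeta_0)>0$ and that the disc is small. Along the arc, the argument of $F_n$ goes from approximately $0$ to approximately $\pi$. Along the diameter $F_n$ stays in the lower half-plane. So the total change of the argument is $2\pi$.
\end{proof}

\begin{proof}[Proof of the necessity in Proposition~\ref{prop:crit}]
Let $U\in\St$. Its small smooth perturbations are also in $\St$.

\emph{Step 1: condition (S1).} We have $D_U>0$ at real points outside the range of $U$. Suppose that $D_U(c)=0$, with $c=U(y_1)\notin\Sigma$. Let $h_1\geq0$ be smooth, nonzero, and supported in $\{U>c\}$. Let $h_2$ be smooth, equal to $(y-y_1)^2$ near $y_1$, and zero near the other points of $U^{-1}(c)$. For $V=U+t_1h_1+t_2h_2$ with small $t_j$, formula \eqref{eq:Im} shows that $\Im D_V(c)$ has the sign of $-t_2$. If $t_2=0$, then $\Re D_V(c)$ has the sign of $-t_1$. Thus, on a rectangle $|t_1|\leq\delta$, $|t_2|\leq\delta'\ll\delta$, the real part has strictly opposite signs on one pair of sides and the imaginary part on the other. This persists when $c$ is replaced by $c+i\eps$ with small $\eps>0$. The Poincar\'e--Miranda theorem gives an unstable $V$, a contradiction.

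Now fix $c\in\Sigma$. Given small numbers $\delta_a$, $a\in Z_c$, we use fixed cutoffs to define a small smooth perturbation $V$ with $V=U+\delta_a$ on $I_a$. By Lemma~\ref{lem:bv}, for small $z$,
\begin{equation}\label{eq:shift}
D_V(c+z)=\sum_{a\in Z_c}T_a(z-\delta_a)+O(1).
\end{equation}
Below $\delta\to0^+$, and shifts which are not specified are zero.

\emph{Step 2: two critical points.} Suppose $Z_c$ contains several critical points, and take $\delta_a=\pm\delta$ for one of them. Then
\[
\delta^{3/2}D_V(c+\delta\zeta)\to\gamma_a(\zeta\mp1)^{-3/2}+\gamma\zeta^{-3/2},
\]
where $\gamma$ is the sum of the other coefficients. Both $\gamma_a$ and $\gamma$ are nonzero and lie in the closed fourth quadrant, so $-\gamma_a/\gamma\notin[0,\infty)$. The two functions $(1\mp1/\zeta)^{3/2}$ on $\CC_+$ together take every value outside $[0,\infty)$. Hence one of the two limits has a zero in $\CC_+$, and Hurwitz's theorem contradicts the stability of $V$.

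\emph{Step 3: one critical point and simple walls.} Replacing $U$ by $-U$ if needed, assume that $U''>0$ at the critical point of $Z_c$. Write its coefficient in \eqref{eq:asym} as $-i\gamma$, $\gamma>0$, and set $\sigma_c=1$. Let $a\in Z_c$ be a simple wall. For $\delta_a=\delta$,
\[
\delta^{3/2}D_V(c+\delta+\delta^{3/2}\zeta)\to-i\gamma-1/(\nu_a\zeta).
\]
The limit vanishes at $i/(\nu_a\gamma)$, so stability forces $\nu_a<0$. This gives (b).

Let $S$ be as in (c) and $a\in S$. Take $\delta_a=-\delta$. If $Z_c$ contains another simple wall, shift it by $0$ if it lies in $S$, and by $-2\delta$ otherwise. Then
\[
\delta^{3/2}D_V(c-\delta+\delta^{3/2}\zeta)\to\gamma-1/(\nu_a\zeta),
\]
and the limit has a zero with negative derivative at $\zeta_0=1/(\nu_a\gamma)<0$. For real $\zeta$ near $\zeta_0$, the value $c-\delta+\delta^{3/2}\zeta$ has one preimage near each point of $S\cup R_c$, and no others. Hence $\Im D_V\to-\pi K_U(S\cup R_c)$ there, and Lemma~\ref{lem:tip} gives $K_U(S\cup R_c)\geq0$. This also holds after adding to $U$ a small multiple of $(y-a)^2$ cut off near $a$, so the inequality is strict.

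\emph{Step 4: two simple walls and no critical point.} Let $\alpha=U'(0)$ and $\beta=U'(1)$, and take $\delta_0=\pm\delta/\alpha$, $\delta_1=\pm\delta/\beta$. Then
\[
\delta D_V(c+\delta\zeta)\to\frac1{\beta\zeta\mp1}-\frac1{\alpha\zeta\mp1},
\]
which vanishes at $0$ with derivative $\alpha-\beta$. For small real $\zeta$, the value $c+\delta\zeta$ is attained near exactly one wall, namely $1$ for the upper sign and $0$ for the lower sign. Lemma~\ref{lem:tip} gives $(\beta-\alpha)K_U(S\cup R_c)\geq0$ for $S=\{0\}$ and $S=\{1\}$. Perturbations near the walls which fix $U(0)$ and $U(1)$ can change the two factors independently. So neither factor vanishes, and (S2) holds with $\sigma_c=\operatorname{sgn}(\beta-\alpha)$.
\end{proof}

\section{The linearized equation}\label{sec:linear}

Given $\Lambda>0$, we write $I_t=[x_1+\Lambda t,x_2-\Lambda t]$ and $\DD_t=I_t\times[0,1]$.

\begin{proposition}\label{prop:lin}
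Let $U$ be a non-degenerate profile satisfying {\rm(S1)} and {\rm(S2)}. There are $\eps,\Lambda>0$ and $C_0\geq1$ with the following property. Let $u$ solve \eqref{eq:HE} in $\DD_t$ for $0\le t\le T$, with $\|u(t,x,\cdot)-U\|_{C^3}\leq\eps$. Assume that the spatial derivatives of $\omega$ of order at most two are continuous and bounded by $B$. If $\theta$, $g$, and their first spatial derivatives are continuous and
\begin{equation}\label{eq:lin}
\Dt\theta-\dy\omega\,\dx\GG\theta=g,
\end{equation}
then, with $C_1=C_1(U,B)$,
\begin{equation}\label{eq:L2}
\|\theta(t)\|_{L^2(\DD_t)}\leq C_0e^{C_1t}\|\theta(0)\|_{L^2(\DD_0)}+C_1\int_0^te^{C_1(t-t')}\|g(t')\|_{L^2(\DD_{t'})}\,dt'.
\end{equation}
\end{proposition}

We construct a quadratic form on $L^2(0,1)$ for each profile $V$ with $\|V-U\|_{C^3}\le\eps$, prove that it is coercive, and then differentiate it along the solution. Fix a real polynomial $P$ with $P(c)=\sigma_c$ on $\Sigma$. Shrink the intervals $I_a$ so that $P(U)U''>0$ on those around the critical points, which we call the \emph{critical intervals}.

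\subsection{The good unknowns}
Let $r>0$ be small, and let $\eps$ be small depending on $r$. In this subsection $w$ ranges over the non-singular values in the range of $V$. If $|w-c|<r$ with $c\in\Sigma$, we call $a\in Z_c$ \emph{active} when $w\in V(I_a)$, and we say that $w$ is of
\begin{itemize}
\item \emph{type 1} if no critical point is active, and either none or all of the points of $Z_c$ are active;
\item \emph{type 2} if no critical point is active, and some but not all of the points of $Z_c$ are active;
\item \emph{type 3} if a critical point is active.
\end{itemize}
For real $b\in H^1(0,1)$ let
\[
\Phi b=\frac{N_V[b]}{D_V},\qquad \Psi b=\frac{\Im N_V[b]}{\Im D_V}.
\]
Let $\beta(w)$ be a smooth cutoff supported in $\{\dist(w,\Sigma)<r\}$ and equal to $1$ where $\dist(w,\Sigma)\leq r/2$. Define
\[
Qb=\beta\Psi b+(1-\beta)\Re\Phi b\quad\text{on values of types 2 and 3},\qquad Qb=\Re\Phi b\quad\text{elsewhere}.
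\]

\begin{lemma}\label{lem:Q}
The following bounds hold uniformly in $V$.
\begin{itemize}
\item[(i)] On the values of type 1 and those with $\dist(w,\Sigma)\geq r/2$, we have $\|\Phi b\|_{L^2}\leq C\|b\|_{H^1}$ and $|\Phi b|\leq C\|b\|_{C^2}$. The same bounds hold for $\Psi$ on the values of types 2 and 3.
\item[(ii)] For $\rho<r/2$, the $L^2$ norm of $Qb$ on the values of types 1 and 3 within distance $\rho$ of $\Sigma$ is at most $C(\rho+\|V-U\|_{C^3})^{1/2}\|b\|_{H^1}$.
\item[(iii)] On the values of type 2 we have $P(w)K_V(V^{-1}(w))\geq\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
Away from $\Sigma$ we use (S1) and Lemma~\ref{lem:bv}. Let $|w-c|<r$ and $d=|w-c|+\|V-U\|_{C^3}$.

For type 1, integrate by parts in the intervals $I_a$ at the simple walls. This gives $N_V[b]=\sum_{a\in Z_c}n_a[b]+R[b]$, where
\[
n_a[b]=\frac{b(a)}{\nu_a(V)(V(a)-w)}\quad\text{at a simple wall},\qquad n_a[b]=\int_{I_a}\frac{b\,dy}{(V-w)^2}\quad\text{at a critical point}.
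\]
The remainder consists of terms covered by Lemma~\ref{lem:bv}, bounded endpoint terms, and the Cauchy integrals $\int_{I_a}(b/V')'(V-w)^{-1}dy$ at the simple walls. With $n=\sum_a|n_a[1]|\geq\kappa/d$, we therefore have
\[
|n_a[b]|\leq n\|b\|_{L^\infty},\qquad \|R[b]\|_{L^2}\leq C\|b\|_{H^1},\qquad |R[b]|\leq C\|b\|_{C^2}\log n.
\]
The number $n_a[1]$ is negative if $a$ is active and positive otherwise. For type 1 these signs agree, so $|D_V|\geq n/2$. Hence $|\Phi b|\le C\|b\|_{C^2}$ and $|\Phi b|\leq C\|b\|_{L^\infty}+Cd|R[b]|$, which proves (i) and (ii) for this type.

For the other types let $m=\min\{|V'(y)|:V(y)=w\}$. The number of preimages is bounded. For type 2 we have $m\geq\kappa$, and $K_V(V^{-1}(w))$ is close to $K_U(S\cup R_c)$, where $S$ is the active set. So (S2)(c) gives (iii). For type 3 we have $m\leq Cd^{1/2}$. The preimages in the critical interval satisfy $\sigma_cV''\geq\kappa$, and the others satisfy $|V'|\geq\kappa$. In both cases $\sigma_cK_V(V^{-1}(w))\geq\kappa m^{-3}$, and \eqref{eq:Im} yields
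\[
|\Psi b(w)|\leq C\|b\|_{L^\infty}+Cm^{3/2}\sum_{V(y)=w}\frac{|b'|}{|V'|^{1/2}}.
\]
The last term is at most $C\|b'\|_{L^\infty}$. By a change of variables, the sum has $L^2(dw)$ norm at most $C\|b'\|_{L^2}$. This proves the remaining claims.
\end{proof}

Fix a smooth $\chi(y)$ which vanishes near the critical points of $U$ and equals $1$ outside the critical intervals. For real $\theta\in L^2(0,1)$, set $\psi=\GG\theta$, $\eta=\psi'$, and
\begin{equation}\label{eq:xi}
\xi=\chi\,\frac{\eta-(Q\eta)\circ V}{V'}+(1-\chi)\frac{\theta}{V''},\qquad W=\theta-V''\xi,\qquad \Gamma=V'\xi-\eta+(\Phi\eta)\circ V.
\end{equation}
Lemma~\ref{lem:Q} gives $\|\xi\|_{L^2}\leq C\|\theta\|_{L^2}$. The complex function $\Gamma$ will be used only where $V$ stays away from $\Sigma$.

\subsection{Construction of the energy}
Define $\BB_0=0$ and $\BB_{n+1}=\BB_n\LL_V-V^n\GG$. By induction $\LL_V^n=V^n+V''\BB_n$, and $\BB_n$ is the sum of all the products
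\[
(-1)^jV^{i_0}\GG\,(V^{i_1}V'')\,\GG\cdots(V^{i_{j-1}}V'')\,\GG\,V^{i_j},\qquad j\geq1,\quad i_0+\dots+i_j=n-j.
\]
Thus $\BB_n$ is symmetric and maps $L^2$ to $H^1$. Let
\[
A_n(\theta)=\int_0^1V^n(2\theta\xi-V''\xi^2)\,dy+\langle\theta,\BB_n\theta\rangle.
\]
For $P=\sum p_nw^n$ write $A_P=\sum p_nA_n$ and $\BB_P=\sum p_n\BB_n$. Given $M>0$ and a real $\mu\in C_c^\infty(\RR\setminus\Sigma)$, the energy is
\[
E_V(\theta)=A_P(\theta)+M\int_0^1\bigl(W^2+\mu(V)^2|\Gamma|^2\bigr)\,dy.
\]
By (S1) and Lemma~\ref{lem:bv} it is a bounded form, uniformly in $V$, once $\eps$ is small depending on $\mu$.

\begin{lemma}\label{lem:coercive}
There are $M$, $\mu$, and $\kappa,\eps>0$ such that $E_V(\theta)\geq\kappa\|\theta\|_{L^2}^2$ whenever $\|V-U\|_{C^3}\leq\eps$.
\end{lemma}

\begin{proof}
Suppose not. Keep $r$ fixed, take $M=n$, and take $\mu_n=1$ on $\{|w|\le n,\ \dist(w,\Sigma)\geq1/n\}$. We find $V_n\to U$ and $\theta_n$ with $\|\theta_n\|_{L^2}=1$ and $E_{V_n}(\theta_n)\leq1/n$. Since $A_P$ is bounded independently of $n$,
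\begin{equation}\label{eq:small}
W_n\to0,\qquad \mu_n(V_n)\Gamma_n\to0\qquad\text{in }L^2.
\end{equation}
Along a subsequence $\theta_n\rightharpoonup\theta$, $\xi_n\rightharpoonup\xi$, and $\eta_n\to\eta$ uniformly. Then $\theta=U''\xi$. By the compactness of $\BB_P$,
\begin{equation}\label{eq:split}
A_P(\theta_n)=\langle P(\LL_U)\theta,\xi\rangle+\int_0^1P(V_n)V_n''e_n^2\,dy+o(1),\qquad e_n=\xi_n-\xi.
\end{equation}

\emph{Step 1: convergence away from $\Sigma$.} Let $\varphi_n=N_{V_n}[\eta_n]/D_{V_n}$ and $\varphi=N_U[\eta]/D_U$. Let $J\subset\RR\setminus\Sigma$ be a compact interval. By (S1), $\varphi_n$ is holomorphic in a fixed rectangle above $J$, is bounded in $L^2$ on its horizontal sections, and tends to $\varphi$ inside it. Since $\Im\Gamma_n=\Im\varphi_n\circ V_n$, and $\varphi_n$ is real outside the range of $V_n$, we get $\Im\varphi_n\to0$ in $L^2(J)$. The function
\[
\varphi_n(z)-\frac1\pi\int_J\frac{\Im\varphi_n(w)}{w-z}\,dw
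\]
is real on $J$, so it extends by reflection, with locally uniform bounds. By Montel's theorem, $\varphi$ extends holomorphically to $\CC\setminus\Sigma$, with $\varphi(\bar z)=\overline{\varphi(z)}$, and $\varphi_n\to\varphi$ in $L^2_{\rm loc}(\RR\setminus\Sigma)$. Now \eqref{eq:small} gives
\begin{equation}\label{eq:strong}
U'\xi=\eta-\varphi\circ U,\qquad e_n\to0\ \text{ in }L^2(\{\dist(U,\Sigma)\geq\rho\})\ \text{ for every }\rho>0.
\end{equation}

\emph{Step 2: $\varphi=0$.} Let $c\in\Sigma$. Put $j=3/2$ if $Z_c$ contains a critical point, and $j=1$ otherwise. By \eqref{eq:asym}, $|D_U(z)|\geq\kappa|z-c|^{-j}$ near $c$; for two simple walls this uses $U'(0)\neq U'(1)$, which follows from (S2)(b). In particular $|\varphi(z)|\leq C|\Im z|^{-2}$ near $c$. The mean value inequality for $|\varphi|^{1/4}$ gives $|\varphi(z)|\leq C|z-c|^{-2}$, so $c$ is at worst a pole. But
\[
|N_U[\eta](c+i\delta)|\leq C\int_0^1\frac{dy}{(U-c)^2+\delta^2}\leq C\delta^{-j},
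\]
so the singularity is removable. Finally, $\varphi\to\int_0^1\eta=0$ at infinity. Hence $\varphi=0$.

\emph{Step 3: the first term in \eqref{eq:split}.} We now have $\eta=U'\xi$ and $\eta'=U''\xi$, so $\xi$ is constant between consecutive points of $Z$. Extend $\xi$ by zero, and let $[\xi]_a$ be its jump at $a$. Then
\[
0=N_U[\eta](z)=\sum_{a\in Z}\frac{[\xi]_a}{U(a)-z},
\]
so the jumps in each $Z_c$ sum to zero. Therefore $\xi=\sum_c\xi^c$, where the step function $\xi^c$ jumps only on $Z_c$ and vanishes outside the convex hull of $Z_c$. Since $U-c$ and $U'$ vanish at the interior points of $Z_c$, the function $\theta^c=U''\xi^c$ satisfies $\GG\theta^c=(U-c)\xi^c$. Hence $\LL_U\theta^c=c\theta^c$. The expression
\[
c\int U''\xi^c\xi^{c'}=\langle\LL_U\theta^c,\xi^{c'}\rangle=\int UU''\xi^c\xi^{c'}-\langle\GG\theta^c,\theta^{c'}\rangle
\]
is symmetric in $c$ and $c'$, so $\int U''\xi^c\xi^{c'}=0$ for $c\ne c'$. Consequently
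\[
\langle P(\LL_U)\theta,\xi\rangle=\sum_c\sum_{a<b}\sigma_c\bigl(U'(b)-U'(a)\bigr)\bigl(\xi^c|_{(a,b)}\bigr)^2,
\]
where $a<b$ run over consecutive points of $Z_c$. By (S2)(b) this is positive unless $\xi=0$.

\emph{Step 4: the second term in \eqref{eq:split}.} On the critical intervals $P(V_n)V_n''\geq\kappa$. Let $Y$ be their complement, and let $q_n=Q\eta_n$, computed at $V_n$. Let $J_n$ be the set of values of type 2 within distance $\rho<r/2$ of $\Sigma$, and put $\tilde e_n=-(1_{J_n}q_n)\circ V_n/V_n'$. This function is supported in $Y$. The part of $Y$ where $\dist(V_n,\Sigma)<\rho$ has measure at most $C\rho$, and $\eta_n$ and $\xi$ are bounded. So \eqref{eq:strong} and Lemma~\ref{lem:Q}(ii) give $\limsup\|e_n-\tilde e_n\|_{L^2(Y)}\leq C\rho^{1/2}$. By Lemma~\ref{lem:Q}(iii),
\[
\int P(V_n)V_n''\tilde e_n^2\,dy=\int_{J_n}P(w)K_{V_n}(V_n^{-1}(w))\,q_n^2\,dw\geq\kappa\|\tilde e_n\|_{L^2}^2.
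\]
Since $\rho$ is arbitrary, the second term in \eqref{eq:split} is at least $\kappa\|e_n\|_{L^2}^2-o(1)$.

As $A_P(\theta_n)\leq1/n$, Steps 3 and 4 give $\xi=0$ and $e_n\to0$. Then $\theta_n=W_n+V_n''\xi_n\to0$, a contradiction.
\end{proof}

\subsection{The energy identity}
\begin{proof}[Proof of Proposition~\ref{prop:lin}]
We take $V=u(t,x,\cdot)$ and omit it from the notation. The symbol $O_1$ denotes a function of $y$ whose $L^2$ norm is at most $C(\|\theta\|_{L^2_y}+\|g\|_{L^2_y})$ for each $(t,x)$. The symbol $O_2$ denotes a number bounded by $C\|\theta\|_{L^2_y}(\|\theta\|_{L^2_y}+\|g\|_{L^2_y})$. We use repeatedly that
\begin{equation}\label{eq:cons}
\dt\int_0^1f\,dy+\dx\int_0^1uf\,dy=\int_0^1\Dt f\,dy.
\end{equation}
The flow is $C^1$ and preserves area and the walls. So \eqref{eq:cons} holds in distributions whenever $f$ is $C^1$ along almost every particle path, and $f$ and $\Dt f$ are integrable.

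Integrating \eqref{eq:lin} in $y$, we find a function $\Pi(t,x)$ such that
\begin{equation}\label{eq:eta}
\Dt\eta+\eta\,\dx u-\omega\,\dx\psi=h-\Pi,\qquad h=\int_0^y(g+\eta\,\dx\omega).
\end{equation}
Let $L=\dt+z\dx-\dx p\,\partial_z$. Since $\Dt u=-\dx p$, formula \eqref{eq:cons} with $f=b/(u-z)^2$ gives, for $z\in\CC_+$,
\[
LN[b]=N[\Dt b+b\,\dx u]-\int_0^1\frac{\dx b}{u-z}\,dy.
\]
For $b=\eta$ the last integral equals $N[\omega\dx\psi]$, by an integration by parts. Hence
\begin{equation}\label{eq:LN}
LN[\eta]=N[h]-\Pi D,\qquad LD=N[\dx u].
\end{equation}

Along a particle path, $x(t)$ and $w(t)=u$ solve $\dot x=w$, $\dot w=-\dx p$. Two particles with the same $(x,w)$ at one time therefore have the same $(x,w)$ at all times. The vorticity is transported and the walls are invariant. Thus, along almost every path, $w(t)$ is never a singular value of $u(t,x(t),\cdot)$. On such a path the type of $w(t)$ cannot change while $|w(t)-c|<r$, because $w(t)$ does not meet the endpoints of the intervals $V(I_a)$.

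The derivative of $N[b](t,x(t),w(t)+i\delta)$ along the path is $LN[b]-i\delta\,\dx N[b]$, and $\dx N[b]=N[\dx b]-\partial_zN[b\,\dx u]$. For $b=1$ and $b=\eta$, Lemma~\ref{lem:bv} and Cauchy's estimate show that these two terms are $O(\delta^{-1/2})$ and $o(\delta^{-1})$, locally uniformly in $t$. So \eqref{eq:LN} holds at $z=w(t)$, with $L$ replaced by the derivative along the path. As $\Pi$ is real, we obtain
\[
\Dt(\Phi\eta)=-\Pi+\Phi h-\Phi\eta\;\Phi(\dx u),\qquad \Dt(\Psi\eta)=-\Pi+\Psi h-\Psi\eta\;\Psi(\dx u)
\]
wherever the denominators do not vanish, all functions being evaluated at $w=u$.

We have $\|\dx u\|_{C^2_y}\leq C$, and $\Dt\beta(u)$ is bounded. Lemma~\ref{lem:Q}(i) therefore gives $\Dt(Q\eta)=-\Pi+O_1$ on the support of $\chi$, where $|\omega|\geq\kappa$. Likewise $\Dt(\Phi\eta)=-\Pi+O_1$ on the support of $\mu(u)$. Since $\Dt\dy\omega$ is bounded, \eqref{eq:lin} gives $\Dt(\theta/\dy\omega)=\dx\psi+O_1$ on the critical intervals. Combining these facts with \eqref{eq:eta} and $\Dt\omega=0$, we arrive at
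\begin{equation}\label{eq:transport}
\Dt\xi=\dx\psi+O_1,\qquad \Dt W=O_1,\qquad \Dt(\mu(u)\Gamma)=O_1.
\end{equation}

It follows from \eqref{eq:lin} and \eqref{eq:transport} that
\[
\int_0^1\Dt\bigl(u^n(2\theta\xi-\dy\omega\,\xi^2)\bigr)\,dy=2\langle\theta,u^n\GG\dx\theta\rangle+O_2.
\]
Next, $\dt\theta=-\LL\dx\theta-v\dy\theta+g$. The operators $\dt\BB_n$ and $\dx\BB_n$ are bounded on $L^2$, and $\langle\BB_n\theta,v\dy\theta\rangle=O_2$ after an integration by parts. Thus
\[
\dt\langle\theta,\BB_n\theta\rangle+\dx\langle\theta,\BB_{n+1}\theta\rangle=2\langle\theta,(\BB_{n+1}-\BB_n\LL)\dx\theta\rangle+O_2=-2\langle\theta,u^n\GG\dx\theta\rangle+O_2.
\]
The terms which lose a derivative cancel, and $\dt A_n+\dx A_{n+1}=O_2$. Together with \eqref{eq:transport}, this gives
\[
\dt E+\dx F=O_2,\qquad F=A_{wP}+M\int_0^1u\bigl(W^2+\mu(u)^2|\Gamma|^2\bigr)\,dy.
\]
By Lemma~\ref{lem:coercive}, $E$ is comparable to $\|\theta\|_{L^2_y}^2$ and $|F|\leq\Lambda E$, with constants depending only on $U$. We also take $\Lambda\geq\|U\|_{L^\infty}+\eps$. After integration over $I_t$, the boundary terms have a favorable sign. Gr\"onwall's inequality gives \eqref{eq:L2} between almost every pair of times, and then for all times since $\theta$ is continuous.
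\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:crit}]
Let $U$ be non-degenerate and satisfy (S1) and (S2). Adding a constant to a profile only translates $z$, so we may consider profiles of mean zero. Proposition~\ref{prop:lin} applies to every shear flow $V$ which is $C^3$-close to $U$. If $V$ were unstable, the modes $\Re(e^{ik(x-zt)}\psi'')$ would violate \eqref{eq:L2} as $k\to\infty$. So a $C^3$ neighborhood of $U$ consists of stable non-degenerate profiles, and thus lies in $\St$.
\end{proof}

\section{Local existence with stable and analytic regions}\label{sec:exist}

We use the abstract Cauchy--Kowalewski theorem~\cite{Ni} in the following form. Consider $\dt f=\mathcal F(t,f)$ in a decreasing scale of Banach spaces with norms $\|\cdot\|_\rho$, $0<\rho\le\rho_0$. Suppose that $\mathcal F$ is continuous, and that on a ball of fixed radius around the datum it maps the space $\rho$ to the space $\rho'<\rho$ with size and Lipschitz constant at most $C/(\rho-\rho')$. Then there is a unique solution in the space $\rho_0/2$, on a time interval depending only on $C$, $\rho_0$, and the radius.

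\subsection{Construction of the Sobolev solution}
Let $U\in\St$, and let $\eps,\Lambda,C_0$ be as in Proposition~\ref{prop:lin}. We consider times $t\leq|I_0|/(4\Lambda)$, so that the Sobolev constants of $\DD_t$ are uniform.

Let $\omega$ and $\tilde\omega$ be solutions bounded in $H^4(\DD_t)$. They are Lipschitz in time with values in $H^3$, hence continuous with values in $C^2$. The difference $\theta=\tilde\omega-\omega$ solves \eqref{eq:lin} with $g=-\eta\,\dx\tilde\omega+\dx\psi\,\dy\theta$. The Gagliardo--Nirenberg inequality $\|\nabla\theta\|_{L^4}^2\leq C\|\theta\|_{L^2}\|\theta\|_{W^{2,\infty}}$ gives
\begin{equation}\label{eq:g}
\|g\|_{L^2}\leq C\|\theta\|_{L^2}.
\end{equation}
If the profiles of $u$ are within $\eps$ of $U$, we conclude that
\begin{equation}\label{eq:diff}
\|\tilde\omega(t)-\omega(t)\|_{L^2(\DD_t)}\leq C\|\tilde\omega(0)-\omega(0)\|_{L^2(\DD_0)}.
\end{equation}
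No condition on the profiles of $\tilde u$ is needed.

\begin{lemma}\label{lem:local}
Let $\|\omega_0\|_{H^s(\DD_0)}\leq M$ and $\|u_0(x,\cdot)-U\|_{C^3}\leq\eps/2$ on $I_0$. There is a solution in $\DD_t$, $0\le t\le T$, with profiles within $\eps$ of $U$ and $\|\omega(t)\|_{H^s(\DD_t)}\leq C$. Here $T$ and $C$ depend only on $U$, $|I_0|$, $M$, and $s$. The solution belongs to $C([0,T];H^s(\DD_T))$ and depends continuously on $\omega_0$ in this space.
\end{lemma}

\begin{proof}
First let $\omega_0$ be real analytic near $\DD_0$, with profiles within $3\eps/4$ of $U$. Consider
\[
\dt u=-u\dx u+\Bigl(\int_0^y\dx u\Bigr)\dy u+\dx\int_0^1u^2dy
\]
for functions of zero vertical mean which are holomorphic on $I_0^\rho\times[0,1]^\rho$, with the norm $\sup|u|+\sup|\nabla u|$. The Cauchy--Kowalewski theorem gives an analytic solution for a short time. We continue it by propagating analyticity, in the spirit of~\cite{BB}.

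Let $X_m(t)=\max_{|\alpha|\leq m}\|\partial^\alpha\omega\|_{L^2(\DD_t)}$. We work as long as the profiles are within $\eps$ of $U$, $X_4\leq10C_0M$, and $C_1t\leq1$. For $\alpha\neq0$,
\[
\Dt\partial^\alpha\omega+\partial^\alpha v\,\dy\omega=-\partial^\alpha u\,\dx\omega-\sum_{0<\alpha'<\alpha}\binom\alpha{\alpha'}\partial^{\alpha'}(u,v)\cdot\nabla\partial^{\alpha-\alpha'}\omega.
\]
If $\partial^\alpha=\dx^j$, this is \eqref{eq:lin} and we use \eqref{eq:L2}. Otherwise $\|\partial^\alpha v\|_{L^2}\leq CX_{|\alpha|}$, and we use the $L^2$ estimate for the transport equation. The norms of $\partial^{\alpha'}(u,v)$ in $L^2$, $L^4$, and $L^\infty$ are bounded by $CX_{|\alpha'|+1}$, $CX_{|\alpha'|+2}$, and $CX_{|\alpha'|+3}$. We put the factor of lower order in $L^\infty$, except that for $m=4$ the middle term is estimated in $L^4\times L^4$. This gives $X_4(t)\leq3C_0X_4(0)+C\int_0^tX_4^2$ and
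\begin{equation}\label{eq:Xm}
X_m(t)\leq3C_0X_m(0)+C\int_0^t\sum_{1\leq k\leq m/2}\binom mkX_{k+3}X_{m-k+1}\,dt',\qquad m\geq5,
\end{equation}
with $C$ independent of $m$. Also $\|\dt\omega\|_{H^3}\leq C$, so $\|\omega(t)-\omega_0\|_{C^2(\DD_t)}\leq Ct^{1/2}$ by interpolation. Our working assumptions thus persist up to a time $T$ depending only on $U$, $|I_0|$, and $M$.

In each product in \eqref{eq:Xm} both indices are at most $m$, and at most one equals $m$. By induction and Gr\"onwall's inequality,
\begin{equation}\label{eq:tame}
X_s(t)\leq C,\qquad X_{s+1}(t)\leq CX_{s+1}(0).
\end{equation}
Now let $w_m=(m-4)!/(m-3)$. For $m\geq5$ and $1\leq k\leq m/2$,
\[
\binom mkw_{k+3}w_{m-k+1}=\frac{m!}{k^2(m-k)(m-k-1)(m-k-2)^2}\leq\frac{C(m-4)w_m}{k^2}.
\]
Put $H=10C_0M$, and choose $R$ with $3C_0X_m(0)\leq\frac13Hw_mR^{m-4}$ for all $m\geq5$. If $\lambda$ is a large multiple of $H$, then \eqref{eq:Xm}, induction on $m$, and continuity in $t$ give
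\[
X_m(t)\leq Hw_m(Re^{\lambda t})^{m-4},\qquad m\geq4.
\]
Indeed, under these bounds the integral term in \eqref{eq:Xm} is at most $CH/\lambda$ times the right side. So the radius of analyticity and the analytic norm are controlled up to time $T$, and the solution extends to $[0,T]$.

For general $\omega_0$ we follow Bona and Smith~\cite{BS}. Extend $\omega_0$ to $\RR^2$ by a bounded linear operator, and let $\omega_0^n$ be the truncation to frequencies below $2^n$. The numbers
\[
c_n=2^{ns}\|\omega_0^{n+1}-\omega_0^n\|_{L^2}+2^{-n}\|\omega_0^n\|_{H^{s+1}}
\]
form an element of $\ell^2$ which depends continuously on $\omega_0\in H^s$. For large $n$ the first part, with $CM$ in place of $M$, gives solutions $\omega^n$ on a common interval. By \eqref{eq:diff} and \eqref{eq:tame}, $\|\omega^{n+1}-\omega^n\|_{L^2}\leq C2^{-ns}c_n$ and $\|\omega^n\|_{H^{s+1}}\leq C2^nc_n$. Real interpolation between $L^2$ and $H^{s+1}$ yields
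\[
\sup_t\|\omega^{n'}-\omega^n\|_{H^s(\DD_t)}^2\leq C\sum_{j\geq n}c_j^2,\qquad n'>n.
\]
Hence $\omega^n$ converges to a solution, uniformly on compact sets of data. Each $\omega^n$ depends continuously on $\omega_0$, by \eqref{eq:diff} and \eqref{eq:tame}, and therefore so does the limit.
\end{proof}

\subsection{Construction of the analytic solution}
To avoid analyticity in $y$ we use the semi-Lagrangian variables of \cite{Za,Br}. For $\by\in[0,1]$ we solve
\begin{equation}\label{eq:SL}
\dt\bu+\bu\dx\bu+\dx p=0,\qquad \dt\varrho+\dx(\varrho\bu)=0,\qquad p=-\int_0^1\varrho\bu^2\,d\by,
\end{equation}
with $\bu=u_0$ and $\varrho=1$ at $t=0$. No $\by$ derivative occurs. The Cauchy--Kowalewski theorem, for bounded holomorphic functions on $\Ian^\rho$ with values in the algebra $H^{s+1}(0,1)$, gives a solution on $[0,T]\times\Ian^{\tau/2}$. At real points it is real, and $\varrho\geq1/2$ if $T$ is small.

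The moments $m_0=\int\varrho\,d\by-1$ and $m_1=\int\varrho\bu\,d\by$ solve $\dt m_0+\dx m_1=0$ and $\dt m_1+m_0\dx p=0$ with zero data. They vanish by the uniqueness part of the same theorem. So $Y=\int_0^{\by}\varrho$ is a diffeomorphism of $[0,1]$, of class $C^{s+1}$ in $(x,\by)$. Define
\[
u(t,x,Y)=\bu,\qquad v(t,x,Y)=\dt Y+\bu\,\dx Y.
\]
The first equation in \eqref{eq:SL} becomes $\Dt u+\dx p=0$, the second becomes $\dx u+\dy v=0$, and $v$ vanishes on the walls. This solves \eqref{eq:HE}. The vorticity is continuous in time with values in $H^s_{\rm loc}$, with uniformly local bounds over $\Ian^{\tau/4}\cap\RR$.

\subsection{Glueing the local solutions}
Cover the compact set of profiles in Theorem~\ref{thm:line} by finitely many $C^3$ balls with centers $U_i\in\St$ and radii $\eps_i/4$, and let $\Lambda$ be the largest of the corresponding speeds. There is $d\in(0,\tau/12)$ such that, for each $x_0\in\Ist$, the profiles over $[x_0-4d,x_0+4d]$ are within $\eps_i/2$ of one $U_i$. Lemma~\ref{lem:local} gives solutions over $[x_0-3d,x_0+3d]$ with a common bound and a common time $T\leq d/\Lambda$.

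Restrict these solutions to $(x_0-d,x_0+d)$, and restrict the analytic solution to $\Ian^d\cap\RR$. These open sets cover $\RR$. If $x$ lies in two of them, both solutions are defined over $[x-2d,x+2d]$, and at least one comes from Lemma~\ref{lem:local}. By \eqref{eq:diff} they agree near $x$ on $[0,T]$. They therefore define the solution claimed in Theorem~\ref{thm:line}.

\subsection{Uniqueness}
Let $\tilde u$ be another solution in the class of Theorem~\ref{thm:line}, equal to $u$ up to a time $t_1<T$. We show that they agree for a further time independent of $t_1$. Near $\Ist$ this follows from \eqref{eq:diff}.

Near $\Ian$, transport the label $\by(t_1,x,y)$ by the flow of $\tilde u$. This flow has bounded first derivatives, so $\dy\by$ stays positive for a uniform time. In these labels $\tilde u$ and $1/\dy\by$ satisfy the first two equations of \eqref{eq:SL}, with the pressure $\tilde p$, along the characteristics $\ddot x=-\dx\tilde p$. For this given holomorphic $\tilde p$, the two equations also have a holomorphic solution with the same values at $t_1$. Both solutions are determined by the characteristics, so they coincide. The third equation of \eqref{eq:SL} then holds at real points, and hence in a complex neighborhood of $\Ian$. Uniqueness for \eqref{eq:SL} gives $\tilde u=u$. This completes the proof of Theorem~\ref{thm:line}.

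\begin{proof}[Proof of Theorem~\ref{thm:iff}(i)]
The profiles of a periodic datum form a compact subset of $C^3$, and $\St$ is open. So $\OO$ is open, and the construction above, with $\Ian=\emptyset$, applies with the same $U_i$, $d$, and $T$ to all data near a given point of $\OO$. The solutions are periodic by uniqueness. The remaining claims follow from Lemma~\ref{lem:local} and \eqref{eq:diff}.
\end{proof}

\section{Necessity of strong stability}\label{sec:nec}

\begin{lemma}\label{lem:resolvent}
Suppose that $F_M$ contains the ball of radius $2\delta$ around $\omega_*$. If $\|\omega_0-\omega_*\|_{H^s}<\delta$ and $V=u_0(x_0,\cdot)$ for some $x_0$, then
\begin{equation}\label{eq:res}
\|(\LL_V-z)^{-1}\|_{L^2\to L^2}\leq\frac{2M}{\delta\,\Im z},\qquad z\in\CC_+.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Theta_0\in C_c^\infty(\RR\times[0,1])$ be real, with $\|\dx^s\Theta_0\|_{L^2}<\delta$. For large $k$, the function $\theta_0^k=k^{1/2-s}\Theta_0(k(x-x_0),y)$ on $\TT\times[0,1]$ satisfies $\|\theta_0^k\|_{H^s}<\delta$ and $\|\theta_0^k\|_{H^j}\leq Ck^{j-s}$. Let $\omega$ and $\omega+\theta^k$ be solutions of norm at most $M$ with the data $\omega_0$ and $\omega_0+\theta_0^k$. Since multiplication by an $H^{s-1}$ function is bounded on $H^{j-1}$, the equation gives $\|\dt\theta^k\|_{H^{j-1}}\leq C\|\theta^k\|_{H^j}$ for $1\leq j\leq s$. By descending induction on $j$,
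\[
\|\theta^k(t)\|_{H^j}\leq C(t+1/k)^{s-j},\qquad 0\le j\le s.
\]
Thus $\Theta^k(t,x,y)=k^{s-1/2}\theta^k(t/k,x_0+x/k,y)$, considered for $|x|<\pi k$, satisfies
\[
\|\Theta^k(t)\|_{L^2}+\|\dx\Theta^k(t)\|_{L^2}\leq C(1+t)^s,\qquad\|\dx^s\Theta^k(t)\|_{L^2}\leq2M.
\]
The function $\theta^k$ solves \eqref{eq:lin} with a source obeying \eqref{eq:g}. After rescaling, the source and the term $v\dy\theta^k$ carry a factor $1/k$ and tend to zero in distributions. The coefficients $u$ and $\dy\omega$ tend locally uniformly to $V$ and $V''$. Hence a weak limit $\Theta$ solves $\dt\Theta+\LL_V\dx\Theta=0$ for all $t>0$, with the datum $\Theta_0$ and $\|\dx^s\Theta(t)\|_{L^2}\leq2M$.

The Fourier transform in $x$ is $\hat\Theta(t,\ell)=e^{-it\ell\LL_V}\hat\Theta_0(\ell)$. Since $\Theta_0$ is arbitrary, Plancherel's theorem gives $\|e^{-it\LL_V}\|\leq2M/\delta$ for all $t$. Now use $(\LL_V-z)^{-1}=i\int_0^\infty e^{-it(\LL_V-z)}dt$.
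\end{proof}

\begin{lemma}\label{lem:morse}
Suppose that \eqref{eq:res} holds for all $V=U+h$ with $h$ smooth and small in some $C^k$. Then $U\in\St$.
\end{lemma}

\begin{proof}
The operators $\LL_V$ have no eigenvalue in $\CC_+$, so $U$ is robustly stable. Suppose that it has a degenerate critical point. After adding a small cubic polynomial, we may assume that $U'(y_1)=U''(y_1)=0$ and $U'''(y_1)=6\gamma\neq0$ at an interior point $y_1$. Reflecting $y$ if needed, we take $\gamma>0$. By Sard's theorem, after adding a small multiple of a cutoff near $y_1$, no other critical point has the value $c=U(y_1)$.

Apply \eqref{eq:res} to $U-\gamma\lambda^2(y-y_1)$ with $\lambda\to0^+$. The bound is invariant under increasing affine changes of $y$ and of the velocity. So it holds, on intervals which exhaust $\RR$, for
\[
V(\by)=\frac{U(y_1+\lambda\by)-c}{\gamma\lambda^3}-\by,
\]
and $V\to V_\infty=\by^3-\by$ in $C^3_{\rm loc}$. Fix a nonzero $b\in C_c^\infty(2,3)$ with $b\geq0$. For $z=i\rho$ with small $\rho>0$, put
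\[
\Pi=\frac{N_V[b](z)}{N_V[1](z)},\qquad \psi=(V-z)\int^{\by}\frac{b-\Pi}{(V-z)^2},
\]
where the integral starts at the left endpoint. Then $\psi$ vanishes at both endpoints and $(V-z)\psi'-V'\psi=b-\Pi$. So $\theta=\psi''$ solves $(\LL_V-z)\theta=b'$, and $\|\theta\|_{L^2}\leq C/\rho$.

At the critical point of $V$ near $1/\sqrt3$ we have $|\psi'|\leq C|\Pi|$. Hence $|\psi'|\leq C|\Pi|+C/\rho$ on $[0,2]$. On this interval $b=0$ and $V''\psi=(V-z)\theta$. Eliminating $\psi$, we get
\[
\frac{\Pi V''}{V-z}=V'\theta-V''\psi'.
\]
The function $V$ has a simple zero near $1$, where $V''$ is close to $6$. Taking $L^2(0,2)$ norms thus gives $\kappa\rho^{-1/2}|\Pi|\leq C|\Pi|+C/\rho$. For small $\rho$ we conclude that $|\Pi|\leq C\rho^{-1/2}$, uniformly in small $\lambda$.

Let $\lambda\to0$. For $|\lambda\by|\le r_0$, with $r_0$ small, we have $|V|\geq|\by|^3/2-|\by|$, and dominated convergence applies. The rest of the interval contributes $O(\lambda^2/\rho)$ to $N_V[1]$, since $c$ is not a critical value there. Therefore
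\begin{equation}\label{eq:contra}
\biggl|\int_\RR\frac{b\,d\by}{(V_\infty-i\rho)^2}\biggr|\leq C\rho^{-1/2}\biggl|\int_\RR\frac{d\by}{(V_\infty-i\rho)^2}\biggr|.
\end{equation}
For small $z\in\CC_+$, the only root of $V_\infty=z$ in the lower half-plane is $\by_0(z)=-z+O(z^3)$. By residues, $\int_\RR(V_\infty-z)^{-1}d\by=2\pi i/(1-3\by_0^2)$, and the $z$ derivative of this function is $O(|z|)$. So the right side of \eqref{eq:contra} tends to $0$ with $\rho$. The left side tends to $\int bV_\infty^{-2}>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iff}(ii)]
Let $\omega_*$ be an interior point of $F_M$. Apply Lemma~\ref{lem:resolvent} to $\omega_0=\omega_*+h'(y)$, noting that \eqref{eq:res} is unaffected by adding a constant to $V$. Lemma~\ref{lem:morse} shows that $\omega_*\in\OO$. Next, solutions bounded in $L^\infty H^s$ are precompact in $C_tH^{s-1}$, so $F_M$ is closed. Hence $F_M\setminus\OO$ is closed and has empty interior, and the union of these sets over $M\in\mathbb N$ is meager.
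\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
For each $\omega_0$ in a small neighborhood of the given datum, $\min_y\omega_0(x,y)$ takes both signs and is attained at an interior point. Where this minimum vanishes, $u_0(x,\cdot)$ has a degenerate critical point. So the neighborhood is disjoint from $\OO$, and Theorem~\ref{thm:iff}(ii) applies. After an affine change of variables, it remains to show that every $V$ which is $C^9$-close to $y^3$ on $[-1,1]$ is stable.

Here $V'''>0$, and $V''$ has one zero $y_*$. If $V'\geq0$, we use Fj\o rtoft's argument. A solution of $(V-z)\psi''=V''\psi$ with $z\in\CC_+$ and $\psi(\pm1)=0$ satisfies
\[
\int|\psi'|^2+\int\frac{V''(V-V(y_*))}{|V-z|^2}|\psi|^2=0,
\]
and $V''(V-V(y_*))\geq0$. Hence $\psi=0$.

Otherwise $V$ has two non-degenerate critical points near $0$, with values $c_1<c_2$. By \eqref{eq:Im}, $\Im D_V>0$ on $(V(-1),c_1)$ and $\Im D_V<0$ on $(c_2,V(1))$. We claim that $\Re D_V(w)<0$ for $w\in(c_1,c_2)$. Write $V-w=qm$, where $q$ is the monic cubic with the same three zeros. These are close to $0$. The function $m$ is a third divided difference of $V$, so it is $C^6$-close to $1$. Hermite interpolation gives $m^{-2}=H+q^2f$, where $H$ is a polynomial of degree at most $5$ close to $1$, and $f$ is uniformly small. Now $\Re D_V(w)$ is the finite part of $\int_{-1}^1(V-w)^{-2}dy$. By partial fractions, the finite part of $\int_{-R}^RHq^{-2}dy$ tends to $0$ as $R\to\infty$. Therefore
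\[
\Re D_V(w)=\int_{-1}^1f\,dy-\lim_{R\to\infty}\int_{1<|y|<R}\frac H{q^2}\,dy,
\]
which is close to $-\int_{|y|>1}y^{-6}dy=-2/5$. This proves the claim.

Follow $\arg D_V$ along the real axis from left to right, passing above the singular values on small semicircles and using \eqref{eq:asym}. It equals $0$ up to $V(-1)$, where it gains $\pi$. It then stays in $(0,\pi)$, tends to $0$ at $c_1$, and gains $3\pi/2$ there. Next it stays in $(\pi/2,3\pi/2)$, tends to $\pi/2$ at $c_2$, and gains $3\pi/2$. Finally it stays in $(\pi,2\pi)$, tends to $\pi$ at $V(1)$, and gains $\pi$. The total is $2\pi$. On a large semicircle $D_V\sim z^{-2}$ contributes $-2\pi$. By the argument principle $D_V$ has no zero in $\CC_+$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} C.~Bardos and S.~Benachour, \emph{Domaine d'analycit\'e des solutions de l'\'equation d'Euler dans un ouvert de $R^n$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{4} (1977), 647--687.
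\bibitem{BS} J.~L.~Bona and R.~Smith, \emph{The initial-value problem for the Korteweg--de Vries equation}, Philos. Trans. Roy. Soc. London Ser. A \textbf{278} (1975), 555--601.
\bibitem{Br} Y.~Brenier, \emph{Homogeneous hydrostatic flows with convex velocity profiles}, Nonlinearity \textbf{12} (1999), 495--512.
\bibitem{CEGP} A.~A.~Chesnokov, G.~A.~El, S.~L.~Gavrilyuk, and M.~V.~Pavlov, \emph{Stability of shear shallow water flows with free surface}, SIAM J. Appl. Math. \textbf{77} (2017), 1068--1087.
\bibitem{Gr} E.~Grenier, \emph{On the derivation of homogeneous hydrostatic equations}, M2AN Math. Model. Numer. Anal. \textbf{33} (1999), 965--970.
\bibitem{HN} D.~Han-Kwan and T.~T.~Nguyen, \emph{Ill-posedness of the hydrostatic Euler and singular Vlasov equations}, Arch. Ration. Mech. Anal. \textbf{221} (2016), 1317--1344.
\bibitem{HR} D.~Han-Kwan and F.~Rousset, \emph{Quasineutral limit for Vlasov--Poisson with Penrose stable data}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{49} (2016), 1445--1495.
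\bibitem{KC} E.~Yu.~Knyazeva and A.~A.~Chesnokov, \emph{Stability criterion of shear fluid flow and the hyperbolicity of the long-wave equations}, Prikl. Mekh. Tekh. Fiz. \textbf{53} (2012), no.~5, 30--37.
\bibitem{KMVW} I.~Kukavica, N.~Masmoudi, V.~Vicol, and T.~K.~Wong, \emph{On the local well-posedness of the Prandtl and the hydrostatic Euler equations with multiple monotonicity regions}, arXiv:1402.1984; SIAM J. Math. Anal. \textbf{46} (2014), 3865--3890.
\bibitem{KTVZ} I.~Kukavica, R.~Temam, V.~Vicol, and M.~Ziane, \emph{Local existence and uniqueness for the hydrostatic Euler equations on a bounded domain}, J. Differential Equations \textbf{250} (2011), 1719--1746.
\bibitem{La} H.~Langer, \emph{Spectral functions of definitizable operators in Krein spaces}, Lecture Notes in Math. \textbf{948}, Springer, 1982, 1--46.
\bibitem{MW} N.~Masmoudi and T.~K.~Wong, \emph{On the $H^s$ theory of hydrostatic Euler equations}, Arch. Ration. Mech. Anal. \textbf{204} (2012), 231--271.
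\bibitem{Me} G.~M\'etivier, \emph{Remarks on the well-posedness of the nonlinear Cauchy problem}, Contemp. Math. \textbf{368} (2005), 337--356.
\bibitem{Ni} T.~Nishida, \emph{A note on a theorem of Nirenberg}, J. Differential Geom. \textbf{12} (1977), 629--633.
\bibitem{Re} M.~Renardy, \emph{Ill-posedness of the hydrostatic Euler and Navier--Stokes equations}, Arch. Ration. Mech. Anal. \textbf{194} (2009), 877--886.
\bibitem{Te85} V.~M.~Teshukov, \emph{On the hyperbolicity of long wave equations}, Dokl. Akad. Nauk SSSR \textbf{284} (1985), 555--559.
\bibitem{Te92} V.~M.~Teshukov, \emph{On Cauchy problem for long wave equations}, Internat. Ser. Numer. Math. \textbf{106}, Birkh\"auser, 1992, 331--338.
\bibitem{Za} V.~E.~Zakharov, \emph{Benney equations and quasiclassical approximation in the method of the inverse problem}, Funct. Anal. Appl. \textbf{14} (1980), 89--98.
\end{thebibliography}

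\end{document}
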